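\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{An Optimal Linearization Theorem for Finitely Differentiable Commuting Circle Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} In this paper, we prove that $d$ commuting $C^r$ circle diffeomorphisms, whose rotation numbers are simultaneously Diophantine with exponent $\tau$, are conjugate to rotations by a diffeomorphism of H\"older--Zygmund class $r-\tau$ whenever $r>1+\tau$. No closeness to rotations is assumed, and both exponents are optimal. Apart from the endpoint $r=1+\tau$, this settles the finitely differentiable form of Moser's problem, whose $C^\infty$ form was solved by Fayad and Khanin. For almost every rotation vector the critical regularity is $1+1/d$.

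\section{Introduction}

Let $f_1,\dots,f_d$ be commuting orientation-preserving diffeomorphisms of the circle $\T=\R/\Z$, with rotation vector $\alpha=(\alpha_1,\dots,\alpha_d)$. Such families appear, for instance, as holonomies of codimension one foliations of tori. If some $\alpha_i$ is irrational, the family is semi-conjugate to the corresponding rotations, and one wants to know whether it consists of rotations in some differentiable coordinate. This amounts to finding one diffeomorphism $u$ which solves the system
\begin{equation}\label{conj}
f_i(u(x))=u(x+\alpha_i),\qquad i=1,\dots,d.
\end{equation}
The natural restriction on the small divisors of \eqref{conj} is the simultaneous Diophantine condition
\begin{equation}\label{dio}
\|k\alpha\|:=\max_{1\le i\le d}{\rm dist}(k\alpha_i,\Z)\ge \gamma k^{-\tau},\qquad k=1,2,\dots .
\end{equation}

Our purpose is to find how many derivatives of the $f_i$ are needed to solve \eqref{conj} under \eqref{dio}, and how many are lost. There are three obstacles. The maps are not close to rotations, so no perturbative scheme can be started directly. Every $\alpha_i$ may be a Liouville number, so the theory of a single map may say nothing. Finally, for $\tau<1$ the critical regularity lies below $C^2$, where even Denjoy's theorem fails for a single map.

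For $d=1$, the local theorem of Arnol'd \cite{Ar} was made global by Herman \cite{He} and extended to all Diophantine numbers by Yoccoz \cite{Yo}. Katznelson and Ornstein \cite{KO} showed that $r>1+\tau$ suffices, with a conjugacy of class $C^{r-\tau-\eps}$ for every $\eps>0$. For $2<r\le3$ see also Sinai and Khanin \cite{SK} and Khanin and Teplinsky \cite{KT}, who obtain the exact H\"older exponent.

For $d\ge2$, Moser \cite{Mo90} introduced \eqref{dio}, solved \eqref{conj} for $C^\infty$ maps close to rotations, and asked for a global theorem. Fayad and Khanin \cite{FK} proved it in the $C^\infty$ and analytic classes. Their argument switches between generators on long strings of continued fraction denominators, and it does not aim at the optimal number of derivatives. Below $C^2$ there is a local result of Kra \cite{Kr}. Deroin, Kleptsyn and Navas \cite{DKN} proved that, for rationally independent rotation numbers, $C^r$ families with $r>1+1/d$ are \emph{topologically} conjugate to rotations, and that wandering intervals can occur for $r<1+1/d$. See also \cite{KN} and the discussion of abelian actions in \cite{Na}. As far as we know, the optimal regularity for differentiable linearization has not been determined for any $d\ge2$.

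Our method uses tools from finitely differentiable KAM theory \cite{Mo66,Ze}, which Li and Shang \cite{LS} apply to vector fields with several time scales. There the data are split into a smooth approximant, on which the iteration acts, and a remainder, which is carried along. Each error is weighted by the scale of its own variable, so that very unequal scales cost nothing. The regularity of the limit is then read from an inverse approximation lemma. We use the first and third devices, and our weighting by the length of the image under $u$ of a short interval resembles the second. The new point is that the iteration is applied to the topological conjugacy itself. It solves no homological equation, and so it also works far from rotations.

Several other ingredients have known origins. Averaging distortion over many paths in $\Z^d$ is the idea of \cite{DKN}. The recursion for maximal lengths in Section 4 and the inequality in Appendix A.3 are modelled on \cite{Yo}, the latter with the cross-ratio technique of \cite{KT}. Multiplying denominators of different generators is taken from \cite{FK}. The examples use the successive conjugations of Anosov and Katok \cite{AK}.

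\section{Statement of results}

We identify circle maps with their lifts to $\R$. We write $|n|$ for the maximum norm, $\|x\|$ for the distance to the integer lattice in this norm, and $|g|_0$ for the supremum norm of a function.

\begin{definition}
For non-integer $s>0$, $C^s=\hat C^s$ is the usual H\"older class. For integer $s\ge1$, $C^s$ has its usual meaning, and $\hat C^s$ is the Zygmund class of all $g\in C^{s-1}$ such that $G=D^{s-1}g$ satisfies $|G(x+t)+G(x-t)-2G(x)|\le C|t|$. We denote by $[g]_s$ the top order seminorm of $C^s$; for integer $s\ge0$ it is $\sup|D^sg|$.
\end{definition}

a) Assume

\medskip
{\bf (H1)} $f_1,\dots,f_d$ are commuting orientation-preserving $C^r$ diffeomorphisms of $\T$ with rotation vector $\alpha$;

\medskip
{\bf (H2)} $\alpha$ satisfies \eqref{dio} for some $\gamma,\tau>0$;

\medskip
{\bf (H3)} $r>1+\tau$.

\medskip
{\bf Remark 2.1} Dirichlet's theorem forces $\tau\ge1/d$. By (H2) some $\alpha_i$ is irrational, so an orientation-preserving solution of \eqref{conj} is unique up to a translation of $x$. The $\alpha_i$ need not be rationally independent.

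\begin{theorem}\label{thm1}
Under Assumptions (H1)--(H3), the system \eqref{conj} is solved by a diffeomorphism $u$ of class $\hat C^{r-\tau}$.
\end{theorem}

For $r\le 2$, Theorem \ref{thm1} is contained in the following statement, which has a separate proof.

\begin{theorem}\label{thm2}
Assume (H1) with $r=1$, and (H2). If every $Df_i$ is $\beta$-H\"older with $\tau<\beta\le1$, then \eqref{conj} is solved by a diffeomorphism of class $C^{1+\beta-\tau}$.
\end{theorem}

{\bf Remark 2.2} For $d=1$, Theorem \ref{thm1} is the theorem of \cite{KO} without the loss of $\eps$. Letting $r\to\infty$ gives the $C^\infty$ theorem of \cite{FK}. Neither result is used in the proof.

\medskip
b) Neither the threshold $1+\tau$ nor the loss $\tau$ can be lowered.

\begin{theorem}\label{thm3}
Let $r\ge1$ and $\tau>0$. Suppose that $\alpha$ has an irrational coordinate and that $\|k\alpha\|\le Ck^{-\tau}$ for infinitely many $k$. Then there is a family satisfying (H1), arbitrarily $C^r$-close to the rotations, for which \eqref{conj} is solved by a homeomorphism $u$ such that

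{\rm (i)} if $r<1+\tau$, then $u$ is not absolutely continuous;

{\rm (ii)} if $r\ge1+\tau$, then $u$ is not of class $C^s$ for any $s>r-\tau$.
\end{theorem}

{\bf Remark 2.3} We do not decide how regular $u$ must be at the endpoint $r=1+\tau$.

\medskip
c) Almost every $\alpha$ satisfies (H2) for each $\tau>1/d$, by the Borel--Cantelli lemma. By Dirichlet's theorem, the inequality in Theorem \ref{thm3} always holds with $\tau=1/d$. Hence Theorems \ref{thm1} and \ref{thm3} give

\begin{corollary}
For almost every $\alpha\in\R^d$ the following holds. If $r>1+1/d$, every family satisfying (H1) is linearized by a diffeomorphism of class $C^s$ for all $s<r-1/d$. If $1\le r<1+1/d$, some such family is not $C^1$-linearizable. In particular, $C^2$ regularity suffices for $C^1$ linearization when $d\ge2$.
\end{corollary}

Section 3 contains the approximation lemmas. Theorem \ref{thm1} with $r>2$ is proved in Section 4, and Theorems \ref{thm2} and \ref{thm3} in Section 5. The Appendix contains the arithmetic estimates and a Denjoy-type inequality. Constants $C$ may depend on the $f_i$, on $d,r,\gamma,\tau$ and on exponents already fixed, but never on points or scales.

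\section{Approximation Lemmas}

a) We need a smoothing operator that is local. Given an integer $P\ge2$, take $\chi\in C_0^\infty(-1,1)$ with $\int\chi=1$ and $\int t^j\chi(t)\,dt=0$ for $1\le j<P$, and put
$$S_\sigma g(x)=\int\chi(t)\,g(x+\sigma t)\,dt .$$
This operator fixes affine functions. It commutes with affine changes of the values of $g$, and with increasing affine changes of $x$ if $\sigma$ is rescaled accordingly.

\begin{lemma}\label{app}
(Approximation Lemma) With the seminorms taken on $[x-\sigma,x+\sigma]$,

{\rm (i)} $|D^mS_\sigma g(x)|\le C\sigma^{s-m}[g]_s$ for $0\le s\le m$;

{\rm (ii)} $|D^m(g-S_\sigma g)(x)|\le C\sigma^{s-m}[g]_s$ for $0\le m\le s\le P$.
\end{lemma}

{\bf Proof} For (i), subtract from $g$ its Taylor polynomial at $x$ of degree less than $s$, and let the derivatives fall on $\chi$. For (ii), subtract from $D^mg$ its Taylor polynomial of degree less than $s-m$, which $S_\sigma$ reproduces. \fin

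b) Take an even $\varphi\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $T_K$, $K\ge1$, multiply the $k$-th Fourier coefficient of a periodic function by $\varphi(k/K)$. The next lemma is classical; see \cite{Zy,Ze} and Lemmas 1 and 3 of \cite{LS}.

\begin{lemma}\label{inv}
(Inverse Approximation Lemma) For continuous periodic $g$ we have $|T_Kg|_0\le C|g|_0$, and $|g-T_Kg|_0\le C_mK^{-m}|D^mg|_0$ if $g\in C^m$. If $s>0$ and $|(T_{2K}-T_K)g|_0\le CK^{-s}$ for all large $K=2^j$, then $g\in\hat C^s$.
\end{lemma}

c) We now describe the function to be approximated. Commuting homeomorphisms of $\T$ preserve a common probability measure. Under (H2) it has no atoms, so its distribution function $h$ is continuous and nondecreasing, with
$$h(y+1)=h(y)+1,\qquad h\circ f_i=h+\alpha_i .$$
It follows that the lifts commute. For $n\in\Z^d$ put $f^n=f_1^{n_1}\cdots f_d^{n_d}$, so that $h\circ f^n=h+\la n,\alpha\ra$.

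For an interval $J$ let $\lambda(J)$ be the length of $h^{-1}(J)$. Then $\lambda$ is a periodic measure of mass one per period. Put
$$\Delta_\delta(x)=\lambda([x,x+\delta]),\qquad L(\delta)=\sup_x\Delta_\delta(x).$$
We have $\delta\le L(\delta)$ and $L(M\delta)\le(M+1)L(\delta)$. If $\lambda$ has no atoms, then $h$ is a homeomorphism, $u=h^{-1}$ solves \eqref{conj}, and $\Delta_\delta(x)=u(x+\delta)-u(x)$. By Denjoy's theorem this is the case when $r\ge2$.

\begin{definition}
The map $u$ is $(\delta,\eta)$-flat if
$$\Big|u(x+t)-u(x)-\frac t\delta\Delta_\delta(x)\Big|\le\eta\Delta_\delta(x)\qquad\text{for all } x\in\R,\ |t|\le\delta .$$
\end{definition}

\begin{lemma}\label{flat}
Let $\lambda$ have no atoms, let $0<\rho\equiv\la n,\alpha\ra \pmod 1$, and suppose $|\log Df^n|_0\le M^{-2}$, with $M$ larger than an absolute constant. Then $u$ is $(M\rho,C/M)$-flat and $L(M\rho)\ge ML(\rho)/2$.
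\end{lemma}

{\bf Proof} Modulo $1$, the map $f^n$ sends $u([x,x+\rho])$ onto $u([x+\rho,x+2\rho])$. Hence $\Delta_\rho(x+j\rho)=\Delta_\rho(x)(1+O(1/M))$ for $|j|\le M+1$. By monotonicity,
$$u(x+t)-u(x)=\Delta_\rho(x)\,(t/\rho+O(1))\qquad\text{for } |t|\le M\rho .$$
Both claims follow by comparing this with the case $t=M\rho$. \fin

\section{Proof of Theorem 1}

In this section $r>2$; the case $r\le2$ follows from Theorem \ref{thm2}.

\medskip
a) {\bf Outline of the proof} Suppose that $u$ is flat at the scale $\delta$. The Iteration Lemma factors $u$ as $U\circ(\id+w)$, where $U$ is smooth at almost that scale and $w$ is nearly invariant under the rotations. The relative error at $x$ is about $\Delta_\delta(x)L(\delta)^{r-2}$. The weights $\Delta_\delta$ have a small sum along suitable paths in $\Z^d$, so we can control a long word $f^n$ with a very small rotation number. This gives flatness at a smaller scale, together with a better bound for $L$.

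We repeat this step until $L(\delta)$ is almost $\delta$. From then on, flatness passes to smaller scales by the Diophantine condition alone, and $u$ is a diffeomorphism with H\"older derivative. A last use of the Iteration Lemma, combined with Lemma \ref{inv}, gives the exact regularity.

\medskip
b) {\bf Iteration Lemma}

\begin{lemma}\label{iter}
(Iteration Lemma) Given $0<\eps\le\frac12$ and $B>0$, there is $\eta_0>0$ with the following property. Suppose that $u$ is $(\delta,\eta)$-flat and $L(\delta)\le\eta\le\eta_0$. Then $u=U\circ v$, where $U$ is a $C^\infty$ circle diffeomorphism, $v=\id+w$ is a circle homeomorphism, and the following hold.

{\rm (v.1)} (Remainder) $|w|_0\le C\eta\delta$. If $u$ is a $C^s$ diffeomorphism with $1<s\le r$, then also $|w|_0\le C(u,s)\delta^s$.

{\rm (v.2)} (Transformation) For $|x'-x|\le\delta/2$,
$$U'(x')=\frac{\Delta_\delta(x)}{\delta}\big(1+O(\eta^{1/2})\big).$$
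Moreover $|U''|\le CU'/\delta$, and $|D^mU|\le C_mU'\,(\eta^\eps\delta)^{1-m}$ for all $m\ge1$.

{\rm (v.3)} (Almost invariance) Put $\psi_i=U^{-1}\circ f_i\circ U$ and $\omega=L(\delta)^{r-2}+\eta^B$. Then
$$|w(x+\alpha_i)-w(x)|\le C\delta\,\omega\,\Delta_\delta(x),\qquad |\log\psi_i'(v(x))|\le C\eta^{-\eps}\omega\,\Delta_\delta(x).$$
\end{lemma}

Note that \eqref{conj} gives $\psi_i(v(x))=v(x+\alpha_i)$.

\medskip
c) {\bf Proof of Theorem 1} In steps c1)--c3) we replace $\tau$ by $\max\{\tau,1\}$. This preserves (H2) and (H3). Choose $c_1>0$ and $c$ with
\begin{equation}\label{par}
3c_1\le\min\{r-2,1\},\qquad \tau(1+c_1)^2<r-1-c_1,\qquad c=\frac{c_1}{20r}.
\end{equation}
Call a pair $(\rho,\ell)\in(0,1)^2$ \emph{admissible} if $\rho\equiv\la n,\alpha\ra\pmod1$ for some $n$, and
\begin{equation}\label{adm}
\begin{gathered}
|\log Df^n|_0\le\ell^{4c},\qquad 2L(\rho)\le\ell^{1+2c},\qquad \log(1/\rho)\le\ell^{-c},\\
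\|k\alpha\|\ge\ell^c\rho\quad\text{for } 0<k\le1/(2\rho).
\end{gathered}
\end{equation}
The \emph{scale} of the pair is $\delta=\rho\ell^{-2c}$. For small $\ell$, Lemma \ref{flat} and \eqref{adm} give
\begin{equation}\label{scale}
\delta\le L(\delta)\le\ell,\qquad u\text{ is }(\delta,\ell^c)\text{-flat},\qquad \|k\alpha\|\ge\ell^{3c}\delta\ \text{ for } 0<k\le1/\delta .
\end{equation}

c1) {\it There are admissible pairs with $\ell$ arbitrarily small.} Call $\rho$ a \emph{return} if $\rho=\|q\alpha_i\|$, where $\alpha_i$ is irrational and $q$ is one of its continued fraction denominators.

Put $C_1=d(1+\tau)+1$. We claim that $[t^{C_1},t]$ contains a return for every small $t$. Suppose not. For irrational $\alpha_i$, the first denominator $q^{(i)}$ with $\|q^{(i)}\alpha_i\|\le t$ satisfies $q^{(i)}\le1/t$ and $\|q^{(i)}\alpha_i\|<t^{C_1}$. For rational $\alpha_i$, let $q^{(i)}$ be its denominator. Then $k=\prod_i q^{(i)}\le t^{-d}$ and $\|k\alpha\|\le t^{C_1-d}$. This contradicts (H2) for $t<\gamma$.

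Fix a large $M>4(2C_1)^{2/c}$. Starting from a small return $\rho_0$, choose returns $\rho_{j+1}\in[(\rho_j/M)^{C_1},\rho_j/M]$. Since $L(\rho)\to0$ as $\rho\to0$, Lemmas \ref{denjoy} and \ref{flat} give
$$L(\rho_{j+1})\le\frac2M L(M\rho_{j+1})\le\frac2ML(\rho_j).$$
Also $\log(1/\rho_{j+1})\le2C_1\log(1/\rho_j)$. Hence $L(\rho_j)(\log(1/\rho_j))^{2/c}\to0$.

For $\rho=\rho_j$ with $j$ large, define $\ell$ by $\ell^{1+2c}=2L(\rho)$. The second and third conditions of \eqref{adm} then hold. The first follows from Lemma \ref{denjoy} and \eqref{par}, and the last from \eqref{cf}.

\medskip
c2) {\it Passage to the next pair.} Let $(\rho,\ell)$ be admissible with $\ell$ small, let $\delta$ be its scale, and put $\delta_1=\delta\ell^{c_1}$. We first find $n\in\Z^d$ and $\rho_+\equiv\la n,\alpha\ra\pmod1$ such that
\begin{equation}\label{next}
|n|\le\frac C{\delta_1},\qquad \frac{\delta_1^\tau}{C}\le\rho_+\le C\delta_1,\qquad \|k\alpha\|\ge\frac{\rho_+}{C}\ \text{ for } 0<k\le\frac1{2\rho_+}.
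\end{equation}
Let $\theta$ be the minimum of $\|k\alpha\|$ over $0<k\le1/\delta_1$. If $\theta\ge\delta_1/4$, Lemma \ref{div}(i) provides $n$ with $\delta_1\le\rho_+\le C\delta_1$, and \eqref{next} holds.

Otherwise let the minimum be attained at $k_0$, and write $k_0\alpha=p_0+\xi$ with $p_0\in\Z^d$ and $|\xi|=\theta$. By minimality, $(k_0,p_0)$ is primitive. Take $\rho_+=\theta$ and $n=\pm k_0{\bf e}_i$, where $|\xi_i|=\theta$ and ${\bf e}_i$ is the $i$-th unit vector. The first two conditions in \eqref{next} follow from (H2). Suppose that $0<k\le1/(2\theta)$ and $k\alpha=p+\zeta$ with $|\zeta|<\theta$. Then $|k_0p-kp_0|=|k\xi-k_0\zeta|<1$. So $(k,p)$ is an integer multiple of $(k_0,p_0)$ and $|\zeta|\ge\theta$, a contradiction. This proves \eqref{next}.

Apply the Iteration Lemma with $\eta=\ell^c$, $\eps=\frac12$ and $B=(r-2)/c$, so that $\omega\le2\ell^{r-2}$. By \eqref{scale}, Lemma \ref{div}(iii) applies with $M=\ell^{-3c}$. Summing over powers of two, and using $\log(2|n|)\le C\log(1/\delta)\le C\ell^{-c}$, we get
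$$\sum_{N\le|n|}N\kappa_N(\delta)\le C\big(|n|\delta+\ell^{-3c}\log(2|n|)\big)\le C\ell^{-c_1}.$$
Now apply Lemma \ref{poin} to the two functions
$$m\mapsto w(x+\la m,\alpha\ra),\qquad m\mapsto\log D(U^{-1}f^mU)(v(x)).$$
Their increments are bounded by (v.3), and their averages by \eqref{aver}. We obtain
\begin{equation}\label{long}
|w(x+\rho_+)-w(x)|\le C\delta\ell^{r-2-c_1},\qquad |\log D(U^{-1}f^nU)|_0\le C\ell^{r-2-c_1-c/2}.
\end{equation}
In particular
$$0<v(x+\rho_+)-v(x)\le\rho_++C\delta\ell^{r-2-c_1}\le C\delta\ell^{c_1}.$$
By (v.2), $U'\le C\ell/\delta$ and $|D\log U'|\le C/\delta$. So \eqref{long} and the chain rule give
\begin{equation}\label{gain}
L(\rho_+)\le C\ell\max\{\rho_+/\delta,\ \ell^{r-2-c_1}\},\qquad |\log Df^n|_0\le C\ell^{c_1}.
\end{equation}

Define $\ell_+$ by
\begin{equation}\label{ellplus}
\ell_+^{1+2c}=C_*\,\ell\max\{\rho_+/\delta,\ \ell^{r-2-c_1}\},
\end{equation}
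where the constant $C_*\ge1$ is so large that $2L(\rho_+)\le\ell_+^{1+2c}$. For small $\ell$,
$$\ell^{r-1}\le\ell_+\le\ell^{1+c_1/2}.$$
The pair $(\rho_+,\ell_+)$ is admissible. Indeed, $C\ell^{c_1}\le\ell_+^{4c}$ because $4c(r-1)<c_1$. Next, $\log(1/\rho_+)\le C\ell^{-c}\le\ell_+^{-c}$. The last condition of \eqref{adm} follows from \eqref{next}.

Let $\delta_+$ be the scale of the new pair. We follow the quantity
$$Z=\frac{\log(1/\delta)}{\log(1/\ell)}-1\ge0 .$$
If the maximum in \eqref{ellplus} is the first term, then $\ell_+/\delta_+=C_*\ell/\delta$, and so
$$Z_+\le\frac{Z}{1+c_1/2}+\frac{\log C_*}{\log(1/\ell_+)}.$$
If it is the second term, we use $\delta_+\ge\rho_+\ge C^{-1}\delta^{\tau(1+c_1)}$ and \eqref{par}. For small $\ell$ they give
$$1+Z_+\le\frac{\tau(1+c_1)^2}{r-1-c_1}\,(1+Z).$$
In both cases $Z_+\le qZ+o(1)$ as $\ell\to0$, with a fixed $q<1$. Iterating, we obtain admissible pairs with $\ell\to0$ and $Z\to0$.

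\medskip
c3) {\it The map $u$ is a diffeomorphism with H\"older derivative.} Choose $0<b\le c/2$ with
$$(1-b)(r-1)\ge\tau+4b(1+\tau).$$
Call $\delta$ \emph{regular} if $L(\delta)\le\delta^{1-b}$ and $u$ is $(\delta,\delta^b)$-flat. By c2) and \eqref{scale}, there are arbitrarily small regular scales.

At such a scale, apply the Iteration Lemma with $\eta=\delta^b$, $\eps=\frac12$ and $B=(r-2)/b$. It gives
$$|w(x+\alpha_i)-w(x)|\le C\delta^{1+\tau+4b(1+\tau)}.$$
Put $\zeta=\delta^{1+4b}$. Given $x$ and $x'$, Lemma \ref{div}(ii) provides $|n|\le C\zeta^{-\tau}$ with $x+\la n,\alpha\ra\in[x',x'+2\zeta]$ modulo $1$. Since $v$ is increasing,
$$w(x')\le w(x+\la n,\alpha\ra)+2\zeta\le w(x)+C\zeta .$$
So the oscillation of $w$ is $O(\delta^{1+4b})$. With $\delta_+=\delta^{1+2b}$, (v.2) now yields
\begin{equation}\label{lin}
u(x+t)-u(x)=U'(v(x))\big(t+O(\delta^{2b}\delta_+)\big),\qquad |t|\le\delta_+ .
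\end{equation}
Hence $u$ is $(\delta_+,C\delta^{2b})$-flat and $L(\delta_+)\le C\delta_+\delta^{-b}$. For small $\delta$, the scale $\delta_+$ is therefore regular.

We obtain regular scales $\delta_{j+1}=\delta_j^{1+2b}$, with transformations $U_j$. By (v.2) and \eqref{lin}, the functions $a_j=\Delta_{\delta_j}/\delta_j$ satisfy
$$|\log a_{j+1}-\log a_j|_0+|\log a_j-\log U_j'|_0\le C\delta_j^{b/2}.$$
So the difference quotients $a_j$ converge uniformly to a positive continuous function, which must be $u'$. Moreover $\log u'$ is within $C\delta_j^{b/2}$ of the function $\log U_j'$, whose Lipschitz constant is at most $C/\delta_j$. Using this for $\delta_{j+1}^2\le|x-x'|\le\delta_j^2$, we see that $\log u'$ is H\"older continuous with exponent $b/8$.

\medskip
c4) {\it The exact regularity.} We return to the original $\tau$. We show that if $u$ is a $C^s$ diffeomorphism with $1<s<r-\tau$, then
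\begin{equation}\label{boot}
u\in\hat C^{s'},\qquad s'=\min\{r-\tau,\ s+(s-1)/2\}.
\end{equation}
By c3), finitely many applications of \eqref{boot} finish the proof.

Choose $0<\eps<\frac12$ so small that
$$(1-2\eps)(r+s-1-\eps)\ge r,\qquad (1-2\eps)(2s-1)\ge s+(s-1)/2 .$$
For large $K$ put $\delta=K^{-(1-2\eps)}$ and $\eta=\delta^{\min\{s-1,1\}/2}$. Then $u$ is $(\delta,\eta)$-flat and $L(\delta)\le C\delta\le\eta$. Apply the Iteration Lemma with this $\eps$ and with $\eta^B=\delta^{r-2}$. Writing $E_i=\psi_i-\id-\alpha_i$, we get
\begin{equation}\label{unif}
|w|_0\le C\delta^s,\qquad |E_i'|_0\le C\delta^{r-1-\eps},\qquad |D^kU^{\pm1}|_0\le C_kK^{(1-\eps)(k-1)}\quad(k\ge1).
\end{equation}
Therefore
\begin{equation}\label{hom}
w(x+\alpha_i)-w(x)=E_i(x+w(x))=E_i(x)+O(K^{-r}).
\end{equation}

Let $F=S_{1/K}f_i$, with $P>r$. By Lemma \ref{app}, $|F-f_i|_0\le CK^{-r}$ and $|D^kF|_0\le C_k\max\{1,K^{k-r}\}$ for $k\ge1$. Fix an integer $m\ge r/\eps$. Each term of $D^m(U^{-1}\circ F\circ U)$ is a product of derivatives of $U^{-1}$, $F$ and $U$, of orders $k\ge1$ with $\sum(k-1)=m-1$. A term containing a factor $D^kF$ with $k\ge r$ is $O(K^{m-r})$. Every other term is $O(K^{(1-\eps)(m-1)})$, which is also $O(K^{m-r})$. Since $\psi_i=U^{-1}\circ F\circ U+O(K^{-r})$, Lemma \ref{inv} gives
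$$|(T_{8K}-T_{K/8})E_i|_0\le CK^{-r}.$$

The trigonometric polynomial $W=(T_{8K}-T_{K/8})w$ has mean zero and degree at most $16K$. By \eqref{hom}, $|W(x+\alpha_i)-W(x)|\le CK^{-r}$. Bernstein's inequality gives $|W'|_0\le32\pi K|W|_0$. Using Lemma \ref{div}(ii) at the scale $1/(64\pi K)$, we find that the oscillation of $W$ is at most $CK^{\tau-r}+\frac12|W|_0$. Hence
$$|W|_0\le CK^{\tau-r}.$$

Finally, $u=U+U'w+O(\delta^{2s-1})$ by (v.2). Put $\Pi=T_{2K}-T_K$ and $A=T_{K/8}U'$. By \eqref{unif} and Lemma \ref{inv},
$$|\Pi(U-\id)|_0+|U'-A|_0\le CK^{-r}.$$
The frequencies of $A(w-W)$ satisfy $|k|\le K/2$ or $|k|\ge7K$, so $\Pi(Aw)=\Pi(AW)$. Thus
$$|\Pi(u-\id)|_0\le C\big(K^{\tau-r}+\delta^{2s-1}\big)\le CK^{-s'},$$
and Lemma \ref{inv} proves \eqref{boot}. \fin

d) {\bf Proof of Iteration Lemma} Fix integers $N\ge2B$ and $P>\max\{r,N/\eps\}$, and put $\sigma_\nu=\eta^{\nu\eps/N}$ for $0\le\nu\le N$. Then
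\begin{equation}\label{sig}
\eta/\sigma_\nu\le\eta^{1/2},\qquad (\sigma_\nu/\sigma_{\nu-1})^P\le\eta .
\end{equation}
Starting from $v_0=u$, define
\begin{equation}\label{rec}
V_\nu=S_{\sigma_\nu\delta}\,v_{\nu-1},\qquad v_\nu=V_\nu^{-1}\circ v_{\nu-1},\qquad \nu=1,\dots,N .
\end{equation}
We take $U=V_1\circ\cdots\circ V_N$ and $v=v_N$, so that $u=U\circ v$.

\medskip
d1) {\it Proof of (v.1) and (v.2).} Fix $x_0$, and put $y_0=u(x_0)$ and $\Delta=\Delta_\delta(x_0)\le\eta$. We use the chart $x=x_0+\delta t$ in the domain of $u$, and the chart $y=y_0+\Delta t$ in its range. All the other domains and ranges in \eqref{rec}, except the range of $V_1$, are read in the first chart. In these charts \eqref{rec} keeps its form, with $\delta=1$, and we keep the same letters.

Flatness says that $|v_0-\id|\le\eta$ on $[-1,1]$. Let
$$I_\nu=\Big[-1+\frac{\nu}{2N},\ 1-\frac{\nu}{2N}\Big].$$
We have $V_\nu-\id=S_{\sigma_\nu}(v_{\nu-1}-\id)$ and $v_{\nu-1}=V_\nu\circ v_\nu$. So for small $\eta_0$, Lemma \ref{app}(i) and induction give
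\begin{equation}\label{vest}
|v_\nu-\id|\le C\eta,\qquad |D^m(V_\nu-\id)|\le C_m\eta\sigma_\nu^{-m}\quad(m\ge0).
\end{equation}
The first estimate holds on $I_\nu$, and the second on the $1/(4N)$-neighbourhood of $I_\nu$. In particular $V_\nu'=1+O(\eta^{1/2})$ and $V_\nu''=O(1)$. As $x_0$ is arbitrary, each $V_\nu$ is a circle diffeomorphism, and \eqref{rec} is well defined.

The first part of (v.1) is contained in \eqref{vest}, and (v.2) follows from \eqref{vest} by the chain rule. If $u$ is a $C^s$ diffeomorphism, then in the original coordinates $|v_1-\id|_0\le C\delta^s$ by Lemma \ref{app}(ii). Also $|v_\nu-\id|_0\le C|v_{\nu-1}-\id|_0$ for $\nu\ge2$. This completes (v.1).

\medskip
d2) {\it Splitting of the generator.} Let $f=f_i$. Near $x_0+\alpha_i$ we use the charts
$$x=x_0+\alpha_i+\delta t,\qquad y=f(y_0)+f'(y_0)\Delta t,$$
and we denote the maps \eqref{rec} in these charts by $\tilde v_\nu$ and $\tilde V_\nu$. Equation \eqref{conj} becomes
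$$\tilde v_0=\Psi_0\circ v_0,\qquad \Psi_0(t)=\frac{f(y_0+\Delta t)-f(y_0)}{f'(y_0)\Delta}.$$
On $[-2,2]$, $\Psi_0-\id$ is $O(\Delta)$ in $C^2$. So $|\tilde v_0-\id|\le C\eta$ on $I_0$, and \eqref{vest} holds for $\tilde v_\nu$ and $\tilde V_\nu$ as well. Put
$$\Psi_\nu=\tilde V_\nu^{-1}\circ\Psi_{\nu-1}\circ V_\nu .$$
Then $\tilde v_\nu=\Psi_\nu\circ v_\nu$, and $\Psi_N$ is $\psi_i$ read in our charts.

Let $\|g\|_{\nu,p}=\max_{m\le p}\sigma_\nu^m\sup_{I_\nu}|D^mg|$. We claim that $\Psi_\nu=\id+e_\nu+z_\nu$, with a smooth part $e_\nu$ and a remainder $z_\nu$ satisfying
\begin{equation}\label{claim}
\|e_\nu\|_{\nu,P}\le C\big(\eta^{\nu/2}\Delta+\Delta^{r-1}\big),\qquad \|z_\nu\|_{\nu,1}\le C\Delta^{r-1}.
\end{equation}
For $\nu=0$ take
$$z_0(t)=\frac{(f-S_\Delta f)(y_0+\Delta t)}{f'(y_0)\Delta}.$$
Lemma \ref{app}(ii) bounds $z_0$ and $z_0'$, and hence also $e_0$ and $e_0'$. The higher derivatives of $e_0$ are $O(\Delta)$, because $|D^mS_\Delta f|\le C\Delta^{2-m}$ for $m\ge2$.

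\medskip
d3) {\it The induction step.} Write $e=e_{\nu-1}$, $z=z_{\nu-1}$, $\bar v=v_{\nu-1}$, $S=S_{\sigma_\nu}$, $V=V_\nu$, $\tilde V=\tilde V_\nu$ and $E=\|e\|_{\nu-1,P}$. Since $\tilde V=V+S(e\circ\bar v)+S(z\circ\bar v)$, we have
$$(\id+e)\circ V=\tilde V+\Gamma,$$
where
$$\Gamma=(e\circ V-e)+(e-Se)+S(e-e\circ\bar v)-S(z\circ\bar v).$$
We estimate the four terms in the norm $\|\cdot\|_{\nu,P}$.

By Lemma \ref{app}(i), the fourth term is at most $C\Delta^{r-1}$, and the third is at most $CE\eta/\sigma_{\nu-1}$. By Lemma \ref{app}(ii) and \eqref{sig}, the second is at most $C\eta E$. For the first, the chain rule and \eqref{vest} give
$$\sigma_\nu^m\big|D^m(e\circ V)-(D^me)\circ V\big|\le CE\eta/\sigma_\nu,\qquad m\le P .$$
If $m<P$, the mean value theorem bounds $\sigma_\nu^m|(D^me)\circ V-D^me|$ by $CE\eta/\sigma_\nu$. If $m=P$, this quantity is at most $2(\sigma_\nu/\sigma_{\nu-1})^PE\le2\eta E$. Altogether,
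\begin{equation}\label{gam}
\|\Gamma\|_{\nu,P}\le C\big(\eta^{1/2}E+\Delta^{r-1}\big)\le\sigma_\nu .
\end{equation}

Now $\Psi_\nu=\tilde V^{-1}\circ(\tilde V+\Gamma+z\circ V)=\id+e_\nu+z_\nu$, where
\begin{align*}
e_\nu&=\Gamma\int_0^1(\tilde V^{-1})'\circ(\tilde V+t\,\Gamma)\,dt,\\
z_\nu&=(z\circ V)\int_0^1(\tilde V^{-1})'\circ(\tilde V+\Gamma+t\,z\circ V)\,dt .
\end{align*}
By \eqref{vest}, the $m$-th derivative of $(\tilde V^{-1})'$ is $O(\sigma_\nu^{-m})$. Together with \eqref{gam}, this shows that the first integral is bounded in $\|\cdot\|_{\nu,P}$ and the second in $\|\cdot\|_{\nu,1}$. So \eqref{claim} holds for $\nu$.

\medskip
d4) {\it Proof of (v.3).} Since $N\ge2B$, \eqref{claim} gives
$$|\Psi_N-\id|+\eta^\eps|\Psi_N'-1|\le C\omega\Delta\qquad\text{on } I_N=[-\tfrac12,\tfrac12].$$
We evaluate this at $v_N(0)\in I_N$, where
\begin{align*}
\Psi_N(v_N(0))-v_N(0)&=\delta^{-1}\big(w(x_0+\alpha_i)-w(x_0)\big),\\
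\Psi_N'(v_N(0))&=\psi_i'(v(x_0)).
\end{align*}
As $\eta^{-\eps}\omega\Delta$ is small, this is (v.3) at $x_0$. \fin

\section{Proof of Theorems 2 and 3}

In the setting of Theorem \ref{thm2} we do not know in advance that $h$ is injective. We begin with a Denjoy inequality that holds below $C^2$.

\begin{lemma}\label{low}
Under the assumptions of Theorem \ref{thm2}, for every $A\ge1$ there is $C$ such that, for $0<\delta\le\frac12$,
$$|\log Df^m|_0\le CL(\delta)^{\beta-\tau}\qquad\text{if }\ |m|\le A\delta^{-\tau}\ \text{ and }\ \|\la m,\alpha\ra\|\le A\delta .$$
\end{lemma}

{\bf Proof} We may suppose that $A$ exceeds the constant in Lemma \ref{div}(ii). Let $|h(y)-h(y')|\le A\delta$, and let $J$ be the closed interval between $h(y)$ and $h(y')$. The function $\phi(n)=\log Df^n(y)-\log Df^n(y')$ satisfies
$$|\phi(n+{\bf e}_i)-\phi(n)|\le C\lambda(J+\la n,\alpha\ra)^\beta .$$
Consider the averages of the right side over cubes of side $N\le A\delta^{-\tau}$. By Jensen's inequality, \eqref{aver} and Lemma \ref{div}(ii), they are at most $C\min\{L(\delta),N^{-1/\tau}\}^\beta$. Since $\beta>\tau$, Lemma \ref{poin} gives, for $|n|\le A\delta^{-\tau}$,
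\begin{equation}\label{dist}
|\phi(n)|\le C\sum_{j\ge0}2^j\min\{L(\delta),2^{-j/\tau}\}^\beta\le CL(\delta)^{\beta-\tau}.
\end{equation}

Let $g=f^m-p$, with the integer $p$ chosen so that $|h\circ g-h|\le A\delta$. Take $y_0$ with $Dg(y_0)=1$. By commutativity,
$$\log Dg(f^n(y_0))=\log Df^n(g(y_0))-\log Df^n(y_0),$$
which is bounded by \eqref{dist} for $|n|\le A\delta^{-\tau}$. For every $y$, Lemma \ref{div}(ii) provides such an $n$ with $\|h(y)-h(f^n(y_0))\|\le\delta$. A second use of \eqref{dist}, with $m$ in place of $n$, completes the proof. \fin

{\bf Proof of Theorem 2} For small $\delta$, choose $|m|\le C\delta^{-\tau}$ with $\la m,\alpha\ra\equiv\rho\in[2\delta,4\delta]$. Since $L(\delta)\le1$, Lemma \ref{low} gives $\lambda(J+\rho)\ge C^{-1}\lambda(J)$ for every interval $J$. If $|J|=\delta$, then $J$ and $J+\rho$ are disjoint and lie in an interval of length $5\delta$. Thus $L(5\delta)\ge(1+C^{-1})L(\delta)$. It follows that $L(\delta)\le C\delta^{a}$ for some $a>0$. In particular, $\lambda$ has no atoms.

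Let $|t|\le2^{-j_0}$ with $j_0\ge1$. Applying Lemma \ref{div}(ii) to the successive remainders, we write
$$t=\sum_{j\ge j_0}t_j,\qquad t_j\equiv\la m_j,\alpha\ra,\quad |t_j|\le2^{1-j},\quad |m_j|\le C2^{j\tau}.$$
Lemma \ref{low} and a passage to the limit give, for every interval $J$,
\begin{equation}\label{trans}
\lambda(J+t)\le\lambda(J)\exp\Big(C\sum_{j\ge j_0}L(2^{-j})^{\beta-\tau}\Big).
\end{equation}
The series converges. So $\lambda(J+t)$ and $\lambda(J)$ are comparable for all $t$. Integrating over a period in $t$, we get $C^{-1}|J|\le\lambda(J)\le C|J|$.

Now $L(\delta)\le C\delta$, so the exponent in \eqref{trans} can be taken to be $O(|t|^{\beta-\tau})$. The functions $\log(\Delta_\delta/\delta)$ are therefore bounded in $C^{\beta-\tau}$, uniformly in $\delta$. By the Arzel\`a--Ascoli theorem, $\lambda$ has a positive density of class $C^{\beta-\tau}$. This density is $u'$. \fin

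{\bf Proof of Theorem 3} Let $R_i(x)=x+\alpha_i$. Put $s_j=1$ in case (i), and $s_j=r-\tau+1/j$ in case (ii). For $k$ with $\|k\alpha\|\le Ck^{-\tau}$, let
$$\phi(x)=x+a\sin2\pi kx,\qquad a=(4\pi)^{-1}k^{-s_j}.$$
Then $\phi'\ge\frac12$, $|D^m\phi^{-1}|\le C_mk^{m-1}$ for $m\ge1$, and
$$\phi\circ R_i\circ\phi^{-1}-R_i=a\big(\sin2\pi k(\cdot+\alpha_i)-\sin2\pi k(\cdot)\big)\circ\phi^{-1}.$$
The $C^r$ norm of this function is $O(k^{r-\tau-s_j})$, which tends to $0$ as $k\to\infty$. If $U$ is a fixed $C^\infty$ circle diffeomorphism, then $U\circ\phi=U+aU'\sin2\pi k(\cdot)+O(a^2)$. So the $k$-th Fourier coefficient of $U\circ\phi-\id$ has modulus $(\frac12+o(1))a$.

Define $U_0=\id$ and $U_j=U_{j-1}\circ\phi_j$, where $\phi_j$ is as above with parameters $k_j$ and $a_j$. By taking each $k_j$ large enough in terms of the previous ones, we arrange the following.
\begin{itemize}
\item The maps $U_j\circ R_i\circ U_j^{-1}$ converge in $C^r$ to diffeomorphisms $f_i$, as close to $R_i$ as we wish.
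\item Both $U_j$ and $U_j^{-1}$ converge uniformly, so that $u=\lim U_j$ is a homeomorphism.
\item The $k_j$-th Fourier coefficient of $u-\id$ has modulus at least $a_j/4$.
\end{itemize}
Then \eqref{conj} holds, and so the $f_i$ commute and have rotation vector $\alpha$. The Fourier coefficients of an absolutely continuous function are $o(1/k)$, and those of a $C^s$ function are $O(k^{-s})$. This proves (i) and (ii). \fin

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\subsection*{A.1. A Poincar\'e inequality on the lattice}

Let $Q_N=\{0,\dots,N-1\}^d$. For a function $g$ on $\Z^d$ put $A_Ng(m)=N^{-d}\sum_{m'\in Q_N}g(m+m')$.

\begin{lemma}\label{poin}
Suppose that $|\phi(m+{\bf e}_i)-\phi(m)|\le g(m)$ for all $m\in\Z^d$ and all $i$. Put $G_N=\sup A_Ng$. Then, with $N$ running over the powers of two,
$$|\phi(n)-\phi(0)|\le4d\sum_{1\le N\le|n|}NG_N .$$
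\end{lemma}

{\bf Proof} The increments of $A_N\phi$ are bounded by $G_N$. The value $A_{2N}\phi(m)$ is the mean of $A_N\phi$ over $m+N\{0,1\}^d$. Hence $|A_{2N}\phi-A_N\phi|\le dNG_N$. Let $N_*$ be the largest power of two not exceeding $|n|$. Sum these inequalities over $N<N_*$, at $0$ and at $n$, and add $|A_{N_*}\phi(n)-A_{N_*}\phi(0)|\le2dN_*G_{N_*}$. \fin

Let $\kappa_N(\delta)$ be the largest proportion of $m\in Q_N$ for which $\la m,\alpha\ra$ lies in one closed arc of length $\delta$. For $\delta<1$, integrating against $\lambda$ and using Fubini's theorem gives
\begin{equation}\label{aver}
g(m)=\Delta_\delta(x+\la m,\alpha\ra)\quad\Longrightarrow\quad G_N\le\min\{L(\delta),\kappa_N(\delta)\}.
\end{equation}

\subsection*{A.2. An estimate lemma for simultaneous small divisors}

The density statement in (i) below is a form of Khintchine's transference principle; see \cite{Ca}.

\begin{lemma}\label{div}
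Let $0<\delta\le1$.

{\rm (i)} Suppose that $K\ge1$ and $\|k\alpha\|\ge\theta>0$ for $0<k\le K$. Then the points $\la n,\alpha\ra$ with $|n|\le C/\theta$ are $C/K$-dense in $\T$, and $\kappa_N(1/K)\le C/K$ for $N\ge1/\theta$.

{\rm (ii)} Under (H2), the points $\la n,\alpha\ra$ with $|n|\le C\delta^{-\tau}$ are $\delta$-dense in $\T$, and $\kappa_N(\delta)\le C(\delta+N^{-1/\tau})$.

{\rm (iii)} If $M\ge1$ and $\|k\alpha\|\ge\delta/M$ for $0<k\le1/\delta$, then $\kappa_N(\delta)\le C(\delta+M/N)$.

In (i) and (iii) the constants depend only on $d$.
\end{lemma}

{\bf Proof} Let $\mu$ be the law of $\la m-m',\alpha\ra\in\T$, where $m$ and $m'$ are independent and uniform in $Q_{2N}$. Each point of $Q_N$ is a value of $m-m'$ with probability at least $(4N)^{-d}$. Also
$$0\le\hat\mu(k)\le F(k):=\prod_{i=1}^d\min\{1,(N\|k\alpha_i\|)^{-2}\}.$$
Let $\Phi\ge0$ be the Fej\'er kernel with frequencies $|k|<[K]$. It satisfies $\Phi(t)\ge K/C$ for $|t|\le1/(2K)$, and $\Phi(t)\le C/(K\|t\|^2)$ for all $t$. So, for every arc $J$ of length $1/K$,
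\begin{equation}\label{fej}
\mu(J)+\kappa_N(1/K)\le\frac CK\sum_{0\le k\le K}F(k).
\end{equation}

(i) The points $k\alpha$, $0\le k\le K$, are $\theta$-separated in $\T^d$, so each half-open cube of side $\theta$ contains at most one of them. Those with $k\ne0$ have a coordinate at distance at least $\theta$ from $\Z$. Summing over the cubes, we get
$$\sum_{0<k\le K}F(k)\le C(N\theta)^{-2}\qquad\text{for } N\theta\ge1 .$$
With \eqref{fej}, this bounds $\kappa_N(1/K)$.

Now let $N\theta$ be a large constant. Then $\mu*\Phi\ge\frac12$ everywhere, and $\mu(J)\le C/K$ for arcs of length $1/K$. If the support of $\mu$ misses the $A/K$-neighbourhood of $x$, where $A\ge1$, the decay of $\Phi$ gives $\mu*\Phi(x)\le C/A$. Hence $A\le C$, which is the density statement.

(ii) Apply (i) with $\theta=\gamma K^{-\tau}$. For the first claim take $K=C/\delta$. For the second take $K=\min\{1/\delta,(\gamma N)^{1/\tau}\}$; the case $K<1$ is trivial.

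(iii) Put $K=1/\delta$ and $\mathcal B(t)=\{0\le k\le K:\|k\alpha\|\le t\}$. We show that
\begin{equation}\label{bohr}
\#\mathcal B(t)\le C(1+MKt).
\end{equation}
This is clear if distinct elements of $\mathcal B(t)$ differ by at least $1/(8t)$. Otherwise, the least positive $k_0$ with $\|k_0\alpha\|\le2t$ satisfies $k_0<1/(8t)$ and $k_0\le K$. Write $k_0\alpha=p_0+\xi$ with $\delta/M\le|\xi|\le2t$. By minimality, $(k_0,p_0)$ is primitive.

Let $0<l<1/(2|\xi|)$ be a difference of two elements of $\mathcal B(t)$, so that $l\alpha=p+\zeta$ with $|\zeta|\le2t$. Then $|k_0p-lp_0|=|l\xi-k_0\zeta|<1$. Hence $(l,p)=j(k_0,p_0)$ for an integer $j\le2t/|\xi|$. So a half-open interval of length $1/(2|\xi|)$ contains at most $4t/|\xi|$ elements of $\mathcal B(t)$. Consequently $\#\mathcal B(t)\le(1+2K|\xi|)\,4t/|\xi|$, which gives \eqref{bohr}.

It follows that
$$\sum_{0\le k\le K}F(k)\le\sum_{j\ge0}4^{1-j}\,\#\mathcal B(2^j/N)\le C(1+MK/N),$$
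and \eqref{fej} proves (iii). \fin

\subsection*{A.3. A Denjoy-type inequality for one generator}

Let $\alpha_i$ be irrational, let $q<q'$ be large consecutive denominators of its continued fraction, and let $\rho=\|q\alpha_i\|$. We use the following classical facts (see \cite{He}). First,
\begin{equation}\label{cf}
\frac1{2q'}<\rho<\frac1{q'},\qquad \|k\alpha_i\|\ge\rho\ \text{ for } 0<k<q'.
\end{equation}
Second, the points $k\alpha_i$, $0\le k<q'$, cut $\T$ into arcs of length at most $2\rho$. Third, if $f_i\in C^2$, Denjoy's inequality bounds $|\log Df_i^q|_0$ by the variation of $\log Df_i$.

\begin{lemma}\label{denjoy}
Let $r>2$ and $\beta=\min\{r-2,1\}$. Then $|\log Df_i^q|_0\le CL(\rho)^{\beta/2}$.
\end{lemma}

{\bf Proof} Write $f=f_i$ and $\eps=L(\rho)^\beta$, and let $[y,z]_F=(F(y)-F(z))/(y-z)$. Taylor's formula gives
$$\log[y,z]_f=\tfrac12\big(\log Df(y)+\log Df(z)\big)+O(|y-z|^{1+\beta}).$$
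If $|J|\le4\rho$, the intervals $u(J+k\alpha_i)$, $|k|\le q'$, have bounded overlap in $\T$, by \eqref{cf}. Summing along the orbit, we get
\begin{equation}\label{cross}
[y,z]_F=\sqrt{DF(y)DF(z)}\,(1+O(\eps))\qquad\text{for } F=f^k,\ |k|\le q',\ y,z\in u(J).
\end{equation}

Let $g=f^{\pm q}-p$, with the sign and the integer $p$ chosen so that $g\circ u=u(\cdot+\rho)$. By Denjoy's inequality, $a=\sqrt{Dg}$ is bounded above and away from zero. We show that
$$T(y)=\frac1{a(y)}+a(g^{-1}(y))$$
is almost constant. (For a M\"obius map it would be the trace.) Put $y_j=g^j(y)$ and $a_j=a(y_j)$. By \eqref{cross},
\begin{equation}\label{ratio}
\frac{y_1-y_0}{y_0-y_{-1}}=a_{-1}a_0+O(\eps),\qquad T(y)=\frac1{a_0}\cdot\frac{y_1-y_{-1}}{y_0-y_{-1}}+O(\eps).
\end{equation}
Replace $y$ by $F(y)$, where $F=f^k$ and $|k|\le q'$. Since $F$ commutes with $g$, the factor $1/a_0$ is multiplied by $\sqrt{DF(y_0)/DF(y_1)}$. By \eqref{cross}, the other factor is multiplied by the reciprocal of this number, up to $1+O(\eps)$. Hence $T(F(y))=T(y)+O(\eps)$.

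Next let $z=y_0+t(y_1-y_0)$ with $0\le t\le1$. Apply \eqref{cross} for $g$ to the pairs $(z,y_0)$ and $(z,y_{-1})$, and eliminate $g(z)$. With \eqref{ratio} this gives
$$\frac1{a(z)}=\frac1{a_0}+t(a_{-1}-a_0)+O(\eps).$$
Apply it also to the pairs $(g^{-1}(z),y_{-1})$ and $(g^{-1}(z),y_0)$, and add the two resulting expressions for $g^{-1}(z)-y_{-1}$ and $y_0-g^{-1}(z)$. This gives
$$a(g^{-1}(z))=a_{-1}+t(a_0-a_{-1})+O(\eps).$$
So $T(z)=T(y)+O(\eps)$ for $z\in[y,g(y)]$. The intervals $[f^k(y),g^2(f^k(y))]$, $0\le k<q'$, cover the circle. Therefore the oscillation of $T$ is $O(\eps)$.

If $a\not\equiv1$, then $a$ takes values on both sides of $1$. Since $g$ is minimal, there is then a point $y$ with $a(g^{-1}(y))\le1\le a(y)$. Thus $T\le2+C\eps$ everywhere. On the other hand, $T\ge\min a+1/\min a$ at a minimum point of $a$, and $T\ge\max a+1/\max a$ at the image under $g$ of a maximum point. Hence $|\log a|_0\le C\eps^{1/2}$. \fin

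\end{document}
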